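\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\title{Non-existence for the KPZ equation beyond variance blowup:\\ a replica overlap approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

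\begin{document}
\maketitle

\noindent\textsc{Abstract}:
Every known construction of the one-dimensional KPZ equation stops when the noise is a quarter of a derivative rougher than white, although the equation is still subcritical there. We prove that this barrier belongs to the equation and not to the methods. We ask of a solution only that it respond to smooth changes of the noise according to the Feynman--Kac formula, along paths of bounded quadratic variation. No moments, counterterms or approximation scheme are prescribed. For Gaussian noise on the $d$-dimensional torus that is white in time and has an arbitrary stationary covariance $R$ in space, such a solution exists for some positive coupling if and only if $R$ is form-bounded with respect to the Laplacian. In particular, both variance blowup and supercriticality rule out every renormalisation of this kind. The proof combines a dimension-free overlap bound for Gaussian free energies that are only bounded in probability with a comparison inequality for arbitrary laws on path space.

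\smallskip
\noindent\textsc{Keywords}: KPZ equation; variance blowup; renormalisation; directed polymers; form-boundedness.

\noindent\textsc{MSC2020}: Primary 60H17; Secondary 60H15, 60G15, 82D60.

\section{Introduction}

This paper addresses the question of which noises can drive the Kardar--Parisi--Zhang equation \cite{KPZ86},
\begin{equation}\label{eq:KPZ}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2-C+\lambda\xi,\qquad t\in[0,1],\ x\in\bT^d.
\end{equation}
Here $\lambda>0$ is a coupling constant, $C$ is a counterterm that is usually infinite, and $\xi$ is a centered Gaussian noise, white in time, with spatial covariance $R$. Suppose that $d=1$ and that $\xi$ is $\gamma$ derivatives rougher in space than white noise. The equation is scaling subcritical for $\gamma<1/2$. It has been solved for $\gamma=0$ \cite{BG97,Hai13} and for $\gamma<1/4$, both by regularity structures \cite{Hos16} and through the Cole--Hopf transform \cite{HHLNT17}. At $\gamma=1/4$ the second Picard iterate acquires an infinite variance, which no subtraction of expectations can remove. This phenomenon is called \emph{variance blowup}. Recent works pass the threshold by letting a prefactor vanish with the mollification, and obtain limits driven by a new, independent noise \cite{Hai25,GT25,DG26}. In higher dimensions the obstacle is scaling. The constructions of \cite{Dal99,MT04} end at the critical covariance $|x|^{-2}$, and white noise has been treated with vanishing coupling \cite{MSZ16,CSZ23}.

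These results do not say whether some other renormalisation could solve \eqref{eq:KPZ} at fixed coupling beyond the thresholds. The known necessary conditions, such as those in \cite{CH21,LHW22}, concern the convergence in $L^2$ of one particular Wiener chaos series. Failure in $L^2$ is not conclusive. The Wick-ordered planar heat equation has integrable solutions after its second moment explodes \cite{QRV22}, and critical multiplicative chaos exists without a first moment. For the related problem of lifting fractional Brownian motion with $H\le1/4$, Chevyrev and Ferrucci \cite{CF26} recently excluded local lifts that are square integrable or scale invariant. We are not aware of a non-existence theorem for \eqref{eq:KPZ} that is free of moment assumptions and of a choice of scheme.

We prove such a theorem, with a sharp condition and for every covariance. Our notion of solution uses the part of \eqref{eq:KPZ} that does not see the counterterm: the equation for the \emph{difference} of two solutions whose noises differ by a smooth function. We require its Feynman--Kac representation, with paths of bounded quadratic variation; see Definition~\ref{def:sol}. This adapts Shamov's definition of Gaussian multiplicative chaos \cite{Sha16}, used for the heat equation in \cite{QRV22}, but we do not ask the expectation to be Wiener measure or even to be $\sigma$-finite. The main result, Theorem~\ref{thm:main}, states that a solution exists for some $\lambda>0$ if and only if
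\begin{equation}\label{eq:FB}
\big|\ip{R,|\varphi|^2}\big|\le \mathrm{const}\cdot\|\varphi\|_{H^1}^2\qquad\text{for all trigonometric polynomials }\varphi .
\end{equation}
This is the form-boundedness condition for Schr\"odinger operators studied in \cite{MV02}. Under \eqref{eq:FB}, the classical second moment method gives the Cole--Hopf solution at small coupling. So either that method works or there is no solution at all. For $d=1$ the condition reads $R\in H^{-1}$, which for power laws is exactly $\gamma<1/4$.

The new part is necessity, and it has two steps. Section~\ref{sec:free} shows that if a Gaussian free energy lies in a bounded window with positive probability, then the overlap of two replicas has an exponential moment under some law on the configurations. The closest earlier result is due to Shamov \cite{Sha16}. He obtains all polynomial moments of the overlap when the chaos has a $\sigma$-finite expectation, and announces a second moment without that assumption. In Section~\ref{sec:paths} we show that such an exponential moment, under \emph{any} law on paths of bounded quadratic variation, forces \eqref{eq:FB}. Since $R$ may be a signed distribution, we compare chaos expansions after grouping their vertices into squares. The main theorem is proved in Section~\ref{sec:KPZ}. Section~\ref{sec:power} gives the complete phase diagram for power laws, and Section~\ref{sec:examples} treats cutoff approximations and a logarithmic example.

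\section{Preliminaries}\label{sec:prelim}

Let $\bT^d=\bR^d/\bZ^d$, $e_k(x)=e^{2\pi i k\cdot x}$, $\ip{k}=(1+|k|^2)^{1/2}$ and $\|\varphi\|_{H^1}^2=\sum_k\ip{k}^2|\hat\varphi(k)|^2$. On the torus, $|x|$ is the distance to the origin. The letters $c$ and $C$ denote positive constants that may change from line to line.

A \emph{spectrum} is an even function $w:\bZ^d\to[0,\infty)$, and its covariance is the formal series $R=\sum_kw_ke_k$. Let $S_0=\{|k|\le1\}$ and $S_j=\{2^{j-1}<|k|\le2^j\}$ for $j\geq1$. Put $R_j=\sum_{k\in S_j}w_ke_k$ and $R_{\le N}=\sum_{j\le N}R_j$. Since $w\ge0$, the best constant in \eqref{eq:FB} is
\[
\|R\|_*=\sup\Big\{\sum_{p,q}w_{p-q}a_pa_q\ :\ a\ge0\text{ finitely supported},\ \sum_p\ip{p}^2a_p^2\le1\Big\}.
\]
It is monotone in $w$, and $\|R_{\le N}\|_*\uparrow\|R\|_*$. We have
\begin{equation}\label{eq:tests}
\sum_k\frac{w_k^2}{\ip{k}^2}\le\|R\|_*^2,\qquad\qquad \sum_{|k|\le r}w_k\le C_d\,r^2\|R\|_*\quad(r\ge1).
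\end{equation}
The first bound follows by polarising the form and taking one argument supported at $0$. The second follows by testing with $a=\one_{\{|p|\le2r\}}$.

Fix an orthonormal basis of $L^2[0,1]$ made of smooth real functions. Multiply its elements by the non-zero functions among $\sqrt{w_0}$, $\sqrt{2w_k}\cos(2\pi k\cdot x)$ and $\sqrt{2w_k}\sin(2\pi k\cdot x)$, with one $k$ from each pair $\pm k\ne0$. List the products as $f_1,f_2,\dots$. The noise is $\xi=\sum_ig_if_i$, where $g=(g_i)$ is a sequence of independent standard Gaussian variables. For a path $B\in\cC:=C([0,1];\bR^d)$, let
\[
X_i(B)=\int_0^1f_i(t,B_t)\dd t,\qquad
V(B)=\sup_{n\ge0}\ \sum_{l=0}^{2^n-1}\osc\big(B;[l2^{-n},(l+1)2^{-n}]\big)^2,
\]
where $\osc$ is the diameter of the image. For Brownian motion the $n$-th sum has constant mean and variance $O(2^{-n})$, so $V<\infty$ almost surely. Let $I_N$ be the set of indices whose spatial frequency satisfies $|k|\le2^N$. By Parseval's identity, the \emph{overlap} of two paths is
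\begin{equation}\label{eq:overlap}
\sum_{i\in I_N}X_i(B)X_i(B')=\int_0^1R_{\le N}(B_t-B'_t)\dd t .
\end{equation}
Suppose that $B,B'$ are independent with the same law, and that $I$ is finite or contained in some $I_N$. Then, for $\theta>0$,
\begin{equation}\label{eq:mono}
\bE\exp\Big(\theta\sum_{i\in I}X_i(B)X_i(B')\Big)=\sum_{D\ge0}\frac{\theta^D}{D!}\sum_{i_1,\dots,i_D\in I}\big(\bE\,X_{i_1}(B)\cdots X_{i_D}(B)\big)^2 .
\end{equation}
In particular, the left side increases with $I$.

We work on $\bR^\bN\times\Omega_0$ with a product probability $\bP$. The first factor carries $g$. The second is arbitrary, so solutions may depend on additional randomness, which we suppress in the notation.

\begin{definition}\label{def:sol}
A \emph{Feynman--Kac solution} of \eqref{eq:KPZ} with coupling $\lambda$ is a real random variable $h$, together with a random probability measure $P$ on $\cC$, such that:
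\begin{enumerate}[(i)]
\item for every finitely supported $a\in\bR^\bN$, almost surely,
\[
h(g+a)-h(g)=\log\int\exp\Big(\lambda\sum_ia_iX_i(B)\Big)P(\mathrm dB);
\]
\item with positive probability, $P(V<\infty)>0$.
\end{enumerate}
For $K,L\geq1$ and $\delta\in(0,1]$, the solution has \emph{size} $(K,L,\delta)$ if
\begin{equation}\label{eq:size}
\bP\big(|h|\le L,\ P(V\le K)\ge e^{-L}\big)\ge\delta .
\end{equation}
\end{definition}

By (ii), every solution has some size. The variable $h$ stands for a value $h(1,x)$ of the height, or for an average such as $\log\int e^{h(1,x)}\dd x$. To see why (i) is natural, replace $\xi$ by $\xi+f$ in \eqref{eq:KPZ}, with $f=\sum_ia_if_i$. The resulting change $v$ of the height solves
\[
\partial_tv=\tfrac12\Delta v+\nabla h\cdot\nabla v+\tfrac12|\nabla v|^2+\lambda f,\qquad v(0,\cdot)=0,
\]
whatever the counterterm and the initial condition are. This equation is linear in $e^v$, and (i) is its Feynman--Kac formula. The measure $P$ is the law of the backward diffusion with drift $\nabla h$, that is, the polymer measure; cf.\ \cite{AKQ14}. Condition (ii) is all that we retain of the Laplacian. As $V^{1/2}$ is a seminorm, it holds for a Brownian motion plus any drift with $V<\infty$, however singular the resulting law is with respect to Wiener measure.

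\section{Gaussian free energies with bounded fluctuations}\label{sec:free}

In this section $y$ is a standard Gaussian vector in $\bR^n$. All constants depend only on $L\ge1$ and $\delta\in(0,1]$, and not on $n$.

A partition function that is bounded in probability need not satisfy any moment bound. We first show that a fractional moment bound can be obtained by lowering its weights.

\begin{lemma}\label{lem:prune}
Let $x_1,\dots,x_m\in\bR^n$, and put $Z_u(y)=\sum_iu_ie^{\ip{y,x_i}}$ for $u\in[0,\infty)^m$. Assume that $\bP(|\log Z_q|\le L)\ge\delta$ for some $q\in[0,\infty)^m$. Then there are constants $\sigma\in(0,1/4]$ and $C$, and weights $0\le u\le q$, such that
\[
\bE Z_u^{\sigma}\ge1/C,\qquad \bE Z_u^{2\sigma}\le C .
\]
\end{lemma}

\begin{proof}
Let $\mathcal E$ be a standard exponential variable independent of $y$. Let $\psi$ be the continuous function that equals $0$ on $[-\infty,-L-1]$, equals $1$ on $[-L,L+1]$, equals $-\delta/4$ on $[L+2,\infty)$, and is affine on the two remaining intervals. The function
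\[
J(u)=\bE\,\psi(\log Z_u+\mathcal E)
\]
is continuous on the box $0\le u\le q$, and $J(q)\ge\delta(1-e^{-1})-\delta/4\ge\delta/4$. Let $u$ be a maximiser, so that $u\ne0$. Write $Z=Z_u$ and $\Lambda=\log Z+\mathcal E$. Set
\[
\rho_i(\ell)=e^{-\ell}\,\bE\big[e^{\ip{y,x_i}}\one_{\{\log Z\le\ell\}}\big],\qquad F_i(s)=\int_s^{s+1}\rho_i(\ell)\dd\ell .
\]
Given $y$, the density of $\Lambda$ is $Ze^{-\ell}\one_{\{\log Z\le\ell\}}$. Hence $\Lambda$ has density $\sum_iu_i\rho_i$.

Fix $i$ with $u_i>0$. Since $u_i$ may be decreased within the box,
\[
0\le\partial_iJ(u)=\bE\big[\psi'(\Lambda)e^{\ip{y,x_i}}/Z\big]=\int\psi'(\ell)\rho_i(\ell)\dd\ell=F_i(-L-1)-(1+\delta/4)F_i(L+1).
\]
Differentiation under the expectation is allowed because $\psi$ is Lipschitz, $\Lambda$ has a density, and $e^{\ip{y,x_i}}/Z\le1/u_i$. Also $F_i(L+1)>0$, because $J(u)>0$ forces $\bP(\log Z<L+2)>0$. As $\log Z$ is convex, the function
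\[
(y,\ell,s)\mapsto e^{-\ell+\ip{y,x_i}-|y|^2/2}\,\one_{\{\log Z(y)\le\ell,\ s\le\ell\le s+1\}}
\]
is log-concave. So $F_i$ is log-concave, by Theorem~\ref{thm:prekopa}. With $\kappa=\log(1+\delta/4)/(2L+2)$, it follows that
\[
F_i(s)\le F_i(L+1)\,e^{-\kappa(s-L-1)},\qquad s\ge L+1 .
\]
Multiplying by $u_i$ and summing over $i$ gives $\bP(s\le\Lambda\le s+1)\le e^{-\kappa(s-L-1)}$ for $s\ge L+1$. Take $\sigma=\kappa/4$. Then $\bE Z^{2\sigma}\le\bE e^{2\sigma\Lambda}\le C$. Finally,
\[
\delta/4\le J(u)\le\bP(\Lambda>-L-1)\le e^{\sigma(L+1)}\,\bE e^{\sigma\Lambda}=\frac{e^{\sigma(L+1)}}{1-\sigma}\,\bE Z^\sigma . \qedhere
\]
\end{proof}

The main result of this section turns the fractional moment into a bound on overlaps.

\begin{theorem}\label{thm:overlap}
Let $S\subset\bR^n$ be bounded, let $\mu$ be a finite measure on its closure, and let $Z(y)=\int e^{\ip{y,x}}\mu(\mathrm dx)$. Assume that $\bP(|\log Z|\le L)\ge\delta$. Then there are $\theta\in(0,1]$ and $A\geq1$, depending only on $L$ and $\delta$, and a finitely supported probability measure $\nu$ on $S$, such that
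\[
\iint e^{\theta\ip{x,x'}}\,\nu(\mathrm dx)\,\nu(\mathrm dx')\le A .
\]
\end{theorem}

\begin{proof}
Moving each point by at most $\eta$ changes $\log Z(y)$ by at most $\eta|y|$. After replacing $(L,\delta)$ by $(L+1,\delta/2)$, we may therefore assume that $\mu$ is supported on finitely many points $x_i\in S$. Take $u$ and $\sigma$ from Lemma~\ref{lem:prune}, and from now on write $Z=Z_u$. Put
\[
p_i(y)=u_ie^{\ip{y,x_i}}/Z(y),\qquad m_i=\bE[Z^\sigma p_i],\qquad\text{so that}\quad\sum_im_i=\bE Z^\sigma .
\]
By the concavity of $t\mapsto t^\sigma$, for every $a\in\bR^n$,
\[
\bE\,Z(y+a)^\sigma=\bE\Big[Z^\sigma\Big(\sum_ip_ie^{\ip{a,x_i}}\Big)^\sigma\Big]\ge\sum_im_ie^{\sigma\ip{a,x_i}} .
\]
Take $a=\sigma x_j$, multiply by $m_j$ and sum over $j$. The Cameron--Martin formula gives
\[
\Sigma:=\sum_{i,j}m_im_je^{\sigma^2\ip{x_i,x_j}}\le\bE[Z^\sigma Y],\qquad Y=\sum_jm_je^{\sigma\ip{y,x_j}-\sigma^2|x_j|^2/2}.
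\]
Now $\bE Y^2=\Sigma<\infty$, so $\Sigma\le\bE Z^{2\sigma}$ by the Cauchy--Schwarz inequality. Take $\theta=\sigma^2$, and let $\nu$ be proportional to $\sum_im_i\delta_{x_i}$. The double integral is then at most $\bE Z^{2\sigma}/(\bE Z^\sigma)^2\le C^3$.
\end{proof}

\begin{remark}
(i) Nothing is assumed about the total mass of $\mu$, and nothing is claimed about the shape of $\nu$. This is why the next section has to deal with arbitrary laws on paths. (ii) The implication from a bounded second moment to a non-degenerate partition function is Kahane's classical criterion \cite{Kah85}. Theorem~\ref{thm:overlap} is a converse to it, at the price of a smaller coupling.
\end{remark}

\section{The case of paths with bounded quadratic variation}\label{sec:paths}

Throughout this section, $w$ is supported in $\{|k|\le2^N\}$. We fix $K,A\ge1$ and a probability measure $\nu$ on $\{V\le K\}$ such that
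\begin{equation}\label{eq:hyp}
\iint\exp\Big(\int_0^1R(B_t-B'_t)\dd t\Big)\nu(\mathrm dB)\,\nu(\mathrm dB')\le A .
\end{equation}
Constants depend only on $d$, $K$ and $A$. In particular, they do not depend on $N$ or $w$.

Let $B$ and $B'$ now denote independent processes on $[0,\infty)$, each built by placing independent samples of $\nu$ on the intervals $[l,l+1)$, $l\geq0$. Let $b=B-B'$, viewed as a right-continuous path in $\bT^d$. For frequencies $k=(k_1,\dots,k_D)$ and times $s=(s_1,\dots,s_D)$, put
\[
\Gamma(k,s)=\bE\prod_{i=1}^De_{k_i}(b_{s_i})=\Big|\bE\prod_{i=1}^De_{k_i}(B_{s_i})\Big|^2\ge0 .
\]
With $m=\log(2A)$, define
\[
\alpha_D=\int_{0<s_1<\dots<s_D}e^{-ms_D}\sum_{k}w_{k_1}\cdots w_{k_D}\,\Gamma(k,s)\dd s .
\]

\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item $\alpha_D\le2A$ for all $D\ge1$.
\item Almost surely, $\int_{t_0}^{t_0+1}\osc(b;[t,t+\tau])^2\dd t\le C\tau$ for all $t_0\ge0$ and $\tau>0$.
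\end{enumerate}
\end{lemma}

\begin{proof}
(i) For an integer $T$, independence gives $\bE\exp\int_0^TR(b_s)\dd s\le A^T$. Every term of the exponential series has non-negative expectation, since $w,\Gamma\geq0$. So the $D$-th term contributes at most $A^T$. Splitting according to $s_D\in[T-1,T)$ gives $\alpha_D\le\sum_{T\ge1}e^{-m(T-1)}A^T=2A$.

(ii) The torus is bounded, so we may assume that $\tau\le1/2$. For the same reason, the times $t$ for which $[t,t+\tau]$ contains an integer contribute at most $C\tau$. Choose $n$ with $\tau\le2^{-n}<2\tau$. Every other interval $[t,t+\tau]$ is covered by two adjacent dyadic intervals of length $2^{-n}$ inside one unit interval. Each dyadic interval is used for a set of $t$ of measure at most $4\tau$. On each unit interval, the squared oscillations of $b$ over the dyadic intervals sum to at most $4K$.
\end{proof}

Let $Q_r$ be the Poisson kernel on $\bT^d$, that is, the periodisation of $c_d\,r(r^2+|x|^2)^{-(d+1)/2}$. It is a probability density with $\hat Q_r(k)=e^{-2\pi r|k|}$. The explicit formula and the triangle inequality give
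\begin{equation}\label{eq:harnack}
(1+|z|/r)^{-(d+1)}Q_r(x)\le Q_r(x+z)\le(1+|z|/r)^{d+1}Q_r(x).
\end{equation}
Call a positive function $\vartheta$ on $\bT^d$ \emph{$j$-regular} if $\vartheta(x+z)\le(1+2^j|z|)^{2d+2}\vartheta(x)$ for all $x,z$. By \eqref{eq:harnack}, a product of at most two translated Poisson kernels with $r\ge2^{-j}$ is $j$-regular. We need the following weighted Bernstein inequality.

\begin{lemma}\label{lem:bernstein}
There is $\varepsilon=\varepsilon(d)>0$ with the following property. If $f$ has frequencies in $\{|k|\le2^j\}$, $\vartheta$ is $j$-regular and $|z|\le\varepsilon2^{-j}$, then
\[
\|f(\cdot+z)-f\|_{L^2(\vartheta)}\le\tfrac12\|f\|_{L^2(\vartheta)} .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a Schwartz function on $\bR^d$ with $\hat\chi=1$ on the unit ball. Then
\[
f(x+z)-f(x)=\int_{\bR^d}\big(\chi(v+2^jz)-\chi(v)\big)f(x-2^{-j}v)\dd v .
\]
Regularity gives $\|f(\cdot-2^{-j}v)\|_{L^2(\vartheta)}\le(1+|v|)^{d+1}\|f\|_{L^2(\vartheta)}$. By Minkowski's inequality, the norm to be estimated is at most $C_d2^j|z|\,\|f\|_{L^2(\vartheta)}$ whenever $2^j|z|\le1$.
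\end{proof}

The next estimate is the core of the argument. We build a quantity that is dominated by $\alpha_{2D}$ in Fourier space and is non-negative in physical space. The second property lets us remove the unknown path $b$ at a cost of $C^D$. Write $\Pi_j$ for the Fourier projection onto $\{|k|\le2^j\}$.

\begin{proposition}\label{prop:carleson}
For every trigonometric polynomial $\varphi$,
\begin{equation}\label{eq:carleson}
\sum_{j=0}^N4^{-j}\|R_j\,\Pi_j\varphi\|_{L^2}^2\le C\|\varphi\|_{H^1}^2 .
\end{equation}
\end{proposition}

\begin{proof}
Put $\tau_{j,n}=4^{-j}2^{-n}$. Since $R_j$ is real,
\[
U_j(t,x):=\sum_{n\ge0}\frac{2^{-n}}{\tau_{j,n}}\Big(\int_t^{t+\tau_{j,n}}R_j(x+b_s)\dd s\Big)^2\ge0 .
\]
Let $D\ge2$. For $\mathbf j\in\{0,\dots,N\}^D$, let $T_{\mathbf j}$ be the set of $(t_1,\dots,t_D)$ with $t_1\in[0,1]$ and
\[
u_i:=t_{i+1}-t_i\ge4^{-j_i}+4^{-j_{i+1}},\qquad 1\le i<D .
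\]
Define
\[
\Psi_D=\sum_{\mathbf j}\int_{T_{\mathbf j}}e^{-m(t_D-t_1)}\int_{(\bT^d)^D}\prod_{i=1}^DU_{j_i}(t_i,x_i)\prod_{i=1}^{D-1}Q_{\sqrt{u_i}}(x_{i+1}-x_i)\dd x\dd t .
\]

\emph{Step 1: an upper bound.} Expanding the square gives
\[
U_j(t,x)=\iint\kappa_j(t,s,s')\sum_{k,k'\in S_j}w_kw_{k'}\,e_{k+k'}(x)\,e_k(b_s)\,e_{k'}(b_{s'})\dd s\dd s',
\]
where $\kappa_j(t,s,s')=\sum_n2^{-n}\tau_{j,n}^{-1}\one_{\{s,s'\in[t,t+\tau_{j,n}]\}}$. Note that $\int\kappa_j(t,s,s')\dd t\le2$.

Insert this into $\Psi_D$ and take expectations. The factors containing $b$ produce a value of $\Gamma$, which is non-negative. The $x$-integral is the integral of a character against a probability measure, so we may replace it by $1$. The intervals $[t_i,t_i+4^{-j_i}]$ are disjoint and increasing. Hence the $2D$ times $s_i,s'_i$ are ordered, apart from $2^D$ choices of order within the pairs, and the largest of them is at most $(t_D-t_1)+2$. Integrating over $t$ costs at most $2^D$. Finally, $k_i$ determines $j_i$, so no frequency vector is counted twice. By Lemma~\ref{lem:basic}(i),
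\begin{equation}\label{eq:upper}
\bE\Psi_D\le e^{2m}4^D\alpha_{2D}\le C4^D .
\end{equation}

\emph{Step 2: removing the path.} Let $n_j(t)$ be the least $n\geq 0$ with $\osc(b;[t,t+\tau_{j,n}])\le\varepsilon2^{-j}$. By Lemma~\ref{lem:basic}(ii) and Chebyshev's inequality, the set $\{n_j>n\}$ has measure at most $C2^{-n}$ in any unit interval. The same lemma and the bound $\log(1+v)\le v$ control the increments. Thus, for all $t_0\geq 0$, all $j$ and all $u>0$,
\begin{equation}\label{eq:averages}
\int_{t_0}^{t_0+1}n_j(t)\dd t\le C,\qquad\int_{t_0}^{t_0+1}\log\Big(1+\frac{|b_{t+u}-b_t|}{\sqrt u}\Big)\dd t\le C .
\end{equation}

Keep only the term $n=n_j(t)$ in $U_j$, and let $\vartheta$ be $j$-regular. By Lemma~\ref{lem:bernstein}, the average of $R_j(\cdot+b_s)$ over $s\in[t,t+\tau_{j,n}]$ has at least half the $L^2(\vartheta)$ norm of $R_j(\cdot+b_t)$. Therefore
\[
\int U_j(t,x)\vartheta(x)\dd x\ge4^{-n_j(t)-1}\int4^{-j}R_j(x+b_t)^2\vartheta(x)\dd x .
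\]
We apply this to $x_1,\dots,x_D$ in turn. For $x_i$ the weight is the product of the adjacent Poisson kernels, which is $j_i$-regular by the definition of $T_{\mathbf j}$. All the other factors are non-negative and do not depend on $x_i$.

Next substitute $y_i=x_i+b_{t_i}$ and use \eqref{eq:harnack} to remove $b$ from the kernels. The path then appears only through the factor
\[
\prod_{i=1}^D4^{-n_{j_i}(t_i)-1}\prod_{i=1}^{D-1}\Big(1+\frac{|b_{t_{i+1}}-b_{t_i}|}{\sqrt{u_i}}\Big)^{-(d+1)} .
\]
Fix the gaps $u_i$ and integrate over $t_1\in[0,1]$. By Jensen's inequality and \eqref{eq:averages}, the integral of this factor is at least $c^D$. Integrating over the gaps, we obtain almost surely
\begin{equation}\label{eq:lower}
\Psi_D\ge c^D\sum_{\mathbf j}\int_{(\bT^d)^D}\prod_{i=1}^DF_{j_i}(y_i)\prod_{i=1}^{D-1}G_{j_i,j_{i+1}}(y_{i+1}-y_i)\dd y,
\end{equation}
where
\[
F_j=4^{-j}R_j^2,\qquad G_{j,j'}=\int_{4^{-j}+4^{-j'}}^\infty e^{-mu}Q_{\sqrt u}\dd u .
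\]

\emph{Step 3: the spectral radius.} The Fourier coefficients of $F_j$ and $G_{j,j'}$ are non-negative. Suppose that $|p|\le\min(2^j,2^{j'})$. Restrict the integral defining $G_{j,j'}$ to its initial segment of length $\ip{p}^{-2}$. There $u\le3$ and $|p|^2u\le3$, so $\hat G_{j,j'}(p)\ge c\ip{p}^{-2}$. Consider the finite matrix
\[
M(p,q)=\frac1{\ip p\ip q}\sum_{j=0}^N\hat F_j(p-q)\one_{\{|p|,|q|\le2^j\}},\qquad|p|,|q|\le2^N .
\]
It represents the left side of \eqref{eq:carleson} in an orthonormal basis of $H^1$. So it is positive semi-definite, and we must bound $\|M\|$.

Fix $p$. The integrand in \eqref{eq:lower} is non-negative, so multiplying it by $e_p(y_1-y_D)$ cannot increase the modulus of the integral. With $p_0=p_D=p$, the modified sum equals
\[
\sum_{\mathbf j}\ \sum_{p_1,\dots,p_{D-1}}\ \prod_{i=1}^D\hat F_{j_i}(p_i-p_{i-1})\prod_{i=1}^{D-1}\hat G_{j_i,j_{i+1}}(p_i)\ \ge\ c^{D-1}M^D(p,p).
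\]
Together with \eqref{eq:upper} and \eqref{eq:lower}, this gives $M^D(p,p)\le C^D$ for every $p$. Hence $\|M\|^D\le\operatorname{tr}M^D\le(2^{N+1}+1)^dC^D$. Letting $D\to\infty$ yields $\|M\|\le C$.
\end{proof}

A paraproduct decomposition now gives the form bound.

\begin{theorem}\label{thm:paths}
If \eqref{eq:hyp} holds for a probability measure $\nu$ on $\{V\le K\}$, then $\|R\|_*\le C(d,K,A)$.
\end{theorem}

\begin{proof}
First take $\varphi=\sum_{|p|\le2^j}e_p$, for which $\|\varphi\|_{H^1}^2\le C4^j2^{jd}$. The function $R_j\varphi$ has at most $C2^{jd}$ non-zero Fourier coefficients, and their sum is at least $cR_j(0)2^{jd}$. So $\|R_j\varphi\|_{L^2}^2\ge cR_j(0)^22^{jd}$, and \eqref{eq:carleson} gives
\begin{equation}\label{eq:mass}
R_j(0)\le C4^j .
\end{equation}

Now let $\varphi=\sum_pa_pe_p$ with $a\ge0$ and $\|\varphi\|_{H^1}\le1$. Put $\beta_j^2=\sum_{|p|>2^{j-2}}a_p^2$, so that $\sum_j4^j\beta_j^2\le C$. Split $\sum_{p,q}w_{p-q}a_pa_q$ according to the shell $S_j$ that contains $p-q$. The shells $j=0,1$ contribute at most $R_0(0)+R_1(0)\le C$.

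Let $j\ge2$. The terms with $|p|,|q|>2^{j-2}$ contribute at most $R_j(0)\beta_j^2$. If $|q|\le2^{j-2}$, then $|p|>2^{j-2}$. Since all coefficients are non-negative, these terms contribute at most $\|R_j\Pi_j\varphi\|_{L^2}\,\beta_j$. The same holds with $p$ and $q$ exchanged. Summing over $j$, and using \eqref{eq:mass}, \eqref{eq:carleson} and the Cauchy--Schwarz inequality, completes the proof.
\end{proof}

\section{The KPZ equation on the torus}\label{sec:KPZ}

We return to an arbitrary spectrum $w$, and begin with a quantitative form of necessity.

\begin{proposition}\label{prop:nec}
If there is a Feynman--Kac solution with coupling $\lambda$ and size $(K,L,\delta)$, then
\[
\lambda^2\|R\|_*\le C(d,K,L,\delta).
\]
\end{proposition}

\begin{proof}
Fix $N$. If $V(B)\le K$, then $t\mapsto e_k(B_t)$ lies within $2\pi|k|(K2^{-l})^{1/2}$, in $L^2[0,1]$, of a dyadic step function of level $l$ bounded by $1$. For each $k$, these functions therefore form a relatively compact set. So we can choose $n$ such that
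\begin{equation}\label{eq:tail}
\lambda^2\sum_{i\in I_N,\ i>n}X_i(B)^2\le1\qquad\text{whenever }V(B)\le K .
\end{equation}

Let $y=(g_1,\dots,g_n)$, and let $\zeta$ collect all the remaining randomness. Put $x(B)=\lambda(X_1(B),\dots,X_n(B))$, which is a bounded map. Let $P_{y,\zeta}$ be the law of $x(B)$ under $P$, and define
\[
\mu_{y,\zeta}(\mathrm dx)=e^{h(y,\zeta)-\ip{y,x}}P_{y,\zeta}(\mathrm dx).
\]
By Definition~\ref{def:sol}(i) and Fubini's theorem, for almost every $(y,\zeta)$ we have
\[
\int e^{\ip{y',x}}\mu_{y,\zeta}(\mathrm dx)=e^{h(y',\zeta)}\qquad\text{for almost every }y'\in\bR^n .
\]
A compactly supported measure is determined by its Laplace transform, which is continuous. Hence, for almost every $\zeta$, there is one measure $\mu_\zeta$ with $\mu_{y,\zeta}=\mu_\zeta$ for almost every $y$. Choose such a $\zeta$ for which the event in \eqref{eq:size} has conditional probability at least $\delta$.

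Let $S=x(\{V\le K\})$. For almost every $y$ in that event,
\[
\int_{\bar S}e^{\ip{y,x}}\mu_\zeta(\mathrm dx)=e^{h(y,\zeta)}P_{y,\zeta}(\bar S)\in[e^{-2L},e^L].
\]
Apply Theorem~\ref{thm:overlap} to the restriction of $\mu_\zeta$ to $\bar S$, and choose a path for each atom of the resulting measure. We obtain a probability measure $\nu$ on $\{V\le K\}$ such that, for independent $B,B'\sim\nu$,
\[
\bE\exp\Big(\theta\lambda^2\sum_{i\le n}X_i(B)X_i(B')\Big)\le A .
\]
Here $\theta\le1$ and $A$ depend only on $L$ and $\delta$. By \eqref{eq:mono} we may discard the indices outside $I_N$. By \eqref{eq:tail} we may then add the indices of $I_N$ above $n$, at the cost of a factor $e$. In view of \eqref{eq:overlap}, condition \eqref{eq:hyp} holds for the covariance $\theta\lambda^2R_{\le N}$, with $eA$ in place of $A$. Theorem~\ref{thm:paths} bounds $\theta\lambda^2\|R_{\le N}\|_*$ uniformly in $N$, and we let $N\to\infty$.
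\end{proof}

The converse is the standard $L^2$ construction, in the randomized shift form of \cite{Kah85,Sha16}. We include it to verify Definition~\ref{def:sol}. Let $W$ be Wiener measure with starting point uniform in $[0,1]^d$.

\begin{proposition}\label{prop:suff}
Suppose that, for some $\kappa$ and all trigonometric polynomials $\varphi$,
\begin{equation}\label{eq:small}
\lambda^2\ip{R,|\varphi|^2}\le\|\nabla\varphi\|_{L^2}^2+\kappa\|\varphi\|_{L^2}^2 .
\end{equation}
Then there is a Feynman--Kac solution with coupling $\lambda$. It is a function of $g$ alone, and satisfies $\bE e^{2h}\le e^\kappa$ and $\bE[e^hP]=W$.
\end{proposition}

\begin{proof}
Let $B\sim W$ be independent of $g$. The first $n$ coordinates of $g+\lambda X(B)$ have the density
\[
Z_n(g)=\int\exp\Big(\lambda\sum_{i\le n}g_iX_i(B)-\frac{\lambda^2}2\sum_{i\le n}X_i(B)^2\Big)W(\mathrm dB)
\]
with respect to Gaussian measure, and $(Z_n)$ is a martingale. Replacing $\hat\varphi$ by $|\hat\varphi|$ shows that \eqref{eq:small} also holds for each $R_{\le N}$. The difference of two independent Brownian motions has generator $\Delta$. So \eqref{eq:mono}, \eqref{eq:overlap} and the Feynman--Kac formula give, for $N$ large,
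\[
\bE Z_n^2\le\big\langle1,e^{\Delta+\lambda^2R_{\le N}}1\big\rangle\le e^\kappa .
\]
Thus $Z_n\to Z$ in $L^2$, and $Z$ is the density of $g+\lambda X(B)$. Changing finitely many coordinates of $g$ changes $Z_n$ by a factor bounded above and below uniformly in $n$. Hence $\{Z>0\}$ is a tail event, and $Z>0$ almost surely.

Put $h=\log Z$, and let $P$ be the conditional law of $B$ given $g+\lambda X(B)$. Then $\bE[ZP]=W$, which gives (ii). For $F\ge0$ and finitely supported $a$, two applications of the Cameron--Martin formula give
\begin{align*}
\bE[F(g)Z(g+a)]&=\bE\big[Z(g)F(g-a)e^{\ip{a,g}-|a|^2/2}\big]\\
&=\int e^{\lambda\ip{a,X(B)}}\,\bE F(g+\lambda X(B))\,W(\mathrm dB)
=\bE\Big[F(g)Z(g)\int e^{\lambda\ip{a,X}}\dd P\Big].
\end{align*}
This is (i).
\end{proof}

Here $Z$ is the total mass at time $1$ of the It\^o solution of the multiplicative heat equation with flat initial data, so $h$ is the usual Cole--Hopf solution. We can now state the main result.

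\begin{theorem}\label{thm:main}
Let $d\ge1$, and let $w$ be any spectrum. The following are equivalent:
\begin{enumerate}[(a)]
\item equation \eqref{eq:KPZ} has a Feynman--Kac solution for some $\lambda>0$;
\item $\|R\|_*<\infty$;
\item for all small $\lambda>0$, the martingale $(Z_n)$ above converges in $L^2$ and defines a Feynman--Kac solution.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:nec} shows that (a) implies (b). If $\lambda^2\|R\|_*\le4\pi^2$, then \eqref{eq:small} holds with $\kappa=4\pi^2$. So (b) implies (c), and (c) clearly implies (a).
\end{proof}

Some comments on the scope of the theorem are in order.
\begin{enumerate}
\item Non-existence holds without adaptedness, locality, stationarity or a Markov property, and it allows extra randomness. It also covers solutions that are defined at time $1$ but whose polymer is diffusive only with small probability.
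\item A condition such as (ii) in Definition~\ref{def:sol} is needed, because (i) does not mention the Laplacian.
\item The proof uses the Feynman--Kac structure of \eqref{eq:KPZ}. We make no claim about singular equations that lack it. We also do not claim uniqueness, and we do not identify the largest admissible coupling.
\end{enumerate}

\section{Power-law noise}\label{sec:power}

In dimension one, the criterion is exactly the finiteness of the series in \eqref{eq:tests}, whose divergence is the variance blowup of the second Picard iterate.

\begin{proposition}\label{prop:1d}
Let $d=1$. If $\sum_kw_k^2\ip k^{-2}<\infty$, then there is a Feynman--Kac solution for every $\lambda>0$. Otherwise there is none for any $\lambda>0$.
\end{proposition}

\begin{proof}
Non-existence follows from \eqref{eq:tests} and Theorem~\ref{thm:main}. Conversely, $H^1(\bT)$ is an algebra, so $\|R-R_{\le N}\|_*\le C\|R-R_{\le N}\|_{H^{-1}}\to0$. Since $R_{\le N}$ is bounded, \eqref{eq:small} holds for every $\lambda$.
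\end{proof}

For power laws, we obtain the full phase diagram.

\begin{theorem}\label{thm:power}
Let $w_k=\ip k^{2\gamma}$ with $\gamma\in\bR$. Equation \eqref{eq:KPZ} has a Feynman--Kac solution for some $\lambda>0$ if and only if
\[
\gamma<\tfrac14\quad(d=1),\qquad\gamma<0\quad(d=2),\qquad\gamma\le1-\tfrac d2\quad(d\ge3).
\]
Except at the endpoint $\gamma=1-d/2$ with $d\ge3$, a solution then exists for every $\lambda>0$.
\end{theorem}

\begin{proof}
By \eqref{eq:tests}, form-boundedness requires both $\gamma<(2-d)/4$ and $\gamma\le(2-d)/2$. These are the conditions of no variance blowup and of no supercriticality, and together they give the stated ranges.

For $d=1$, sufficiency follows from Proposition~\ref{prop:1d}. Let $d\ge2$ and $\beta=d+2\gamma$, so that $\beta<d$ and $\beta\le2$. By monotonicity in $w$ we may assume that $\beta>0$. Choose $s\in(\beta,d)$. Then $\sum_q\ip{p-q}^{\beta-d}\ip q^{-s}\le C\ip p^{\beta-s}$, and Schur's test gives
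\[
\sum_{p,q}w_{p-q}a_pa_q\le\sum_pa_p^2\ip p^s\sum_qw_{p-q}\ip q^{-s}\le C\sum_p\ip p^\beta a_p^2 .
\]
Thus $\|R\|_*<\infty$. If $\beta<2$, then \eqref{eq:small} holds for every $\lambda$.
\end{proof}

In particular, the one-dimensional equation has no solution in the subcritical range $1/4\le\gamma<1/2$. With space-time white noise, it has no solution in any dimension $d\ge2$. The endpoint for $d\ge3$ is the periodic analogue of the Mueller--Tribe noise \cite{MT04}.

\section{Examples}\label{sec:examples}

Since Proposition~\ref{prop:nec} is uniform in the spectrum, it also constrains approximations.

\begin{example}[Arbitrary counterterms]\label{ex:cutoff}
Let $\xi_r$ be the part of $\xi$ with spatial frequencies $|k|\le r$. Consider, in the Cole--Hopf sense,
\[
\partial_th=\tfrac12\Delta h+\tfrac12|\nabla h|^2+v_r\cdot\nabla h+u_r+\lambda_r\xi_r .
\]
The smooth coefficients $v_r,u_r$ and the initial condition may be chosen freely, provided that they are independent of $\xi_r$. For instance, they may depend on the discarded modes. Let $h_r=h(1,0)$, and let $P_r$ be the polymer measure. The Feynman--Kac formula gives Definition~\ref{def:sol}(i) for the spectrum $w_k\one_{\{|k|\le r\}}$.

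Suppose that $\|R\|_*=\infty$ and $\lambda_r=\lambda>0$. Then Proposition~\ref{prop:nec} shows that, for all constants $c_r$ and all $K,L$,
\[
\bP\big(|h_r-c_r|\le L,\ P_r(V\le K)\ge e^{-L}\big)\longrightarrow0\qquad(r\to\infty).
\]
So no choice of counterterms keeps both the height tight and the polymer diffusive.

Now let $w_k=\ip k^{2\gamma}$, and suppose that this probability stays bounded away from zero for some $K,L$. Then $\lambda_r$ is at most a constant times
\[
\begin{array}{ll}
(\log r)^{-1/4} & \text{if }d=1,\ \gamma=1/4,\\[2pt]
r^{1/4-\gamma} & \text{if }d=1,\ \gamma>1/4,\\[2pt]
(\log r)^{-1/2} & \text{if }d=2,\ \gamma=0,\\[2pt]
r^{1-d/2} & \text{if }d\ge3,\ \gamma=0.
\end{array}
\]
The first, second and fourth bounds follow from \eqref{eq:tests}. For the third, test the form with $a_p=\ip p^{-2}\one_{\{|p|\le r/2\}}$. We recover the scalings of \cite{Hai25} (where $\gamma=1$), \cite{CSZ23} and \cite{MSZ16}. Thus no diffusive renormalisation of this kind allows a coupling of larger order than the ones used there.
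\end{example}

\begin{example}[A logarithmic threshold]
Let $d=2$ and $w_k=(\log(e+|k|))^{-\eta}$ with $\eta>0$. We claim that a solution exists for some $\lambda>0$ if and only if $\eta\ge1$.

Testing with $a_p=\ip p^{-2}\one_{\{|p|\le r\}}$ gives $\|R\|_*\ge c(\log r)^{1-\eta}$, so $\eta\geq1$ is necessary. Conversely, let $\eta\ge1$ and $\sum_p\ip p^2a_p^2\le1$. Put $z_i=\sum_{p\in S_i}a_p$, so that $\sum_iz_i^2\le C$ by the Cauchy--Schwarz inequality. Split the form as in the proof of Theorem~\ref{thm:paths}. The bound \eqref{eq:mass} holds trivially. The terms with one low frequency contribute at most
\[
C\sum_{j\ge2}(z_{j-1}+z_j+z_{j+1})\,\frac1j\sum_{i\le j}z_i,
\]
which is bounded by Hardy's inequality. This proves the claim.

For $1/2<\eta<1$, the series in \eqref{eq:tests} converges and $\sum_{|k|\le r}w_k=o(r^2)$, yet there is no solution. So the two familiar obstructions are not the only ones. This parallels the marginal relevance of disorder for planar lattice polymers, where the sharp scale is also invisible at second order \cite{BL17}.
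\end{example}

\appendix
\section{Appendix}

We record the result on log-concavity used in Lemma~\ref{lem:prune}. A function $f\ge0$ is log-concave if $f(tx+(1-t)x')\ge f(x)^tf(x')^{1-t}$ for all $x,x'$ and $t\in(0,1)$.

\begin{theorem}[Pr\'ekopa \cite{Pre73}]\label{thm:prekopa}
If $f:\bR^k\times\bR^l\to[0,\infty)$ is log-concave and $F(s)=\int_{\bR^l}f(s,z)\dd z$ is finite for every $s$, then $F$ is log-concave on $\bR^k$.
\end{theorem}

\end{document}
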